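\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sG}{\mathsf G}
\newcommand{\sS}{\mathsf S}
\newcommand{\sw}{\mathsf w}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

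\begin{document}

\begin{center}
{\large\bf Gap Universality in Total Variation for Dyson Brownian Motion:\\ the Size of the Equilibrium Window}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider Dyson Brownian motion with any $\beta>0$ and any deterministic initial condition. At time $t$ and energy $E$ set $R=Nt\varrho_t(E)^2/|1+tm_t'(E)|$, where $\varrho_t$ is the semicircular flow and $m_t$ is its Stieltjes transform. We prove that the joint law of $n$ consecutive unfolded gaps is within total variation distance $C(n+(\log R)^p)/R$ of the universal law. As $R\to\infty$, this distance tends to zero if and only if $n=o(R)$. No rigidity, level repulsion or regularity is assumed.
\end{abstract}

\section{Introduction and motivation}

Dyson \cite{Dy} predicted that his Brownian motion (DBM) reaches equilibrium locally long before its global density relaxes. Erd\H os and Schnelli \cite[Theorem 2.1]{ES} proved the following form of this prediction. Let $\beta\ge1$ and let the density be regular near an energy. Assume that rigidity, level repulsion and a continuity estimate hold along the flow. Then, after a time $N^{-1+\epsilon}$, smooth functions of a fixed number of gaps have the same expectation as in the Gaussian ensemble, up to a small negative power of $N$.

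Much has been added since. For $\beta=1,2$, Landon and Yau \cite{LY} independently obtained gap universality from bounds on the initial density alone. Landon, Sosoe and Yau \cite{LSY} proved universality at fixed energy, developing the homogenization method of \cite{BEYY}. Huang and Landon \cite{HL} proved rigidity and a mesoscopic central limit theorem for $\beta\ge1$ and general initial data; see also \cite{DJ} for $\beta=2$. For Wigner initial data, Bourgade \cite{Bo} showed that the gaps of two coupled processes differ by at most $N^{\epsilon}/(N^2t)$, and Zhang \cite{Zh} deduced a rate in Kolmogorov distance for a single gap. For $\beta=2$, determinantal formulas cover further classes of initial data \cite{CNV,AL}. Loop equations provide another route to weak convergence of local statistics \cite{BH}.

These results identify the limit of particular observables, or compare gaps up to a small displacement. They leave open how large a piece of the system is in equilibrium, in the sense that no test distinguishes its gaps from those of the equilibrium process. The entropy method of \cite{ERSY} does give total variation bounds, but it compares a window with the Gibbs measure that has the same random boundary condition.

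In this paper we determine the size of the equilibrium window. It is given by one explicit number $R$, computed from the initial data at a single spectral parameter. In the setting of \cite{ES,LY}, $R$ is of order $Nt$. Compared with \cite[Theorem 2.1]{ES}, our theorem has none of the four hypotheses, holds for all $\beta>0$, and applies as soon as $Nt\to\infty$. Its main new feature is that it covers all bounded measurable functions of $o(R)$ gaps. We prove that this range is sharp for every initial condition. For $\beta\neq2$ we also prove that the error bound is optimal up to logarithmic factors.

\medskip
\noindent{\it Notational conventions:}
Constants $c,C$ depend only on $\beta$. In the proofs $R$ is large, and
\[
\varphi=(\log R)^2,\qquad \sigma=\sqrt{2/\beta},\qquad \fb=1/\beta-1/2 .
\]
We write $a\prec b$ or $a=O_\prec(b)$ if $|a|\le\varphi^Cb$ with a numerical exponent $C$. These exponents do not depend on the number $p$ in Theorem \ref{main}, which is chosen last. An event has \emph{high probability} if its complement has probability $O(R^{-D})$ for every $D$. A function $f$ is \emph{regular of size $a$} if $|\partial^lf|\le C_l\,aR^{-l}$ for all $l\ge0$. Singular integrals are principal values, and $\eta$ is the imaginary part of the spectral parameter.

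\section{Main results}

\subsection{Dyson Brownian motion and the semicircular flow}
Fix $\beta>0$ and real numbers $\lambda_1(0)\le\dots\le\lambda_N(0)$. The DBM is the ordered solution of
\begin{equation}\label{dbm}
\dd\lambda_i=\sqrt{\frac2{\beta N}}\,\dd B_i+\frac1N\sum_{j\ne i}\frac{\dd t}{\lambda_i-\lambda_j}.
\end{equation}
The equation in \cite{ES} has an additional drift $-\lambda_i/2$. It is removed by multiplying the particles by $e^{t/2}$ and using $e^t-1$ as time.

Let $m_0(z)=N^{-1}\sum_i(\lambda_i(0)-z)^{-1}$. For $z\in\mathbb C^+$ let $m_t(z)$ be the unique solution in $\mathbb C^+$ of
\[
m_t(z)=m_0(z+tm_t(z)).
\]
For $t>0$ it is the Stieltjes transform of a probability density $\varrho_t$. It extends continuously to $\mathbb R$, and analytically across the set $\{\varrho_t>0\}$ \cite{Bi}. We unfold the particles with $F_t(x)=N\int_{-\infty}^x\varrho_t$.

\subsection{Main result}
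Let $t>0$ and $\varrho_t(E)>0$. Define
\begin{equation}\label{R}
L=\lceil F_t(E)\rceil,\qquad R=\frac{Nt\,\varrho_t(E)^2}{|1+t\,m_t'(E)|}.
\end{equation}
We show in Appendix \ref{appA} that $0<R\le 2Nt\varrho_t(E)^2$. For $1\le n\le N-L$ let $\sG_n$ be the law of
\[
\big(F_t(\lambda_{L+j}(t))-F_t(\lambda_{L+j-1}(t))\big)_{j=1}^n .
\]

\begin{theorem}\label{main}
For every $\beta>0$ there are constants $C,p$ and probability measures $\sS_n$ on $\mathbb R^n$, $n\geq1$, all depending only on $\beta$, with the following properties.
\begin{itemize}
\item[(a)] For all $N$, all initial data, and all $t,E,n$ as above with $R\ge2$,
\begin{equation}\label{bound}
\TV(\sG_n,\sS_n)\le C\,\frac{n+(\log R)^p}{R}.
\end{equation}
\item[(b)] Along any sequence of such data with $R\to\infty$, we have $\TV(\sG_n,\sS_n)\to0$ if and only if $n/R\to0$.
\item[(c)] Let $\beta\ne2$, let all $\lambda_i(0)=0$, and let $N$ be large. For every $t>0$ and $1\le n\le N/4$ there is an energy $E$ with $R\asymp N$ and $\TV(\sG_n,\sS_n)\ge n/(R(\log R)^p)$.
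\end{itemize}
\end{theorem}

\begin{remark}
Zero initial data give the Gaussian $\beta$-ensemble. In that case $R=2\pi N(\sqrt t\varrho_t(E))^3$, which is comparable to $\min\{F_t(E),N-F_t(E)\}$. Thus $\sS_n$ is the limiting gap law of the Gaussian ensemble at any bulk index. Averaging over the index and using \cite{VV} identifies it with the law of $n$ consecutive gaps under the Palm measure of the $\mathrm{Sine}_\beta$ process of intensity one. We do not use this identification.
\end{remark}

\begin{remark}
Fix an interval $[E_*-\Sigma,E_*+\Sigma]$. Suppose that every subinterval of length $\ell\ge\eta_*$ contains $\asymp N\ell$ initial points, that $\eta_*=o(t)$ and $t=o(1)$, and that $|E-E_*|\le\Sigma/2$. Then $R\asymp Nt$. Indeed, $w=E+tm_t(E)$ satisfies $\frac tN\sum_i|\lambda_i(0)-w|^{-2}=1$. Hence $|w-E|\le\sqrt t$ and $\pi t\varrho_t(E)=\im w\asymp t$. Moreover,
\[
|1+tm_t'(E)|^{-1}=|1-tm_0'(w)|\ge\frac{2t}N\sum_i\frac{(\im w)^2}{|\lambda_i(0)-w|^4}\ge c .
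\]
The counting condition follows from Assumptions (1) and (2a) of \cite{ES}, used at the single time $t_1$.

For fixed $n$ and bounded Lipschitz observables, one may replace $F_t$ by the linear scaling $N\varrho_t(E)$ at a cost $O(\varphi^4/R)$, by Lemma \ref{flow} and Corollary \ref{rig}. So gap universality in the form considered in \cite{ES} holds with error $(\log Nt)^p/(Nt)$.
\end{remark}

\begin{remark}
We do not know whether the logarithmic term in \eqref{bound} can be dropped; it matters only for $n<(\log R)^p$. We also do not determine the best rate for $\beta=2$. Neither question affects part (b).
\end{remark}

\subsection{Strategy of the proof}
After unfolding, the DBM is locally a log-gas of density one whose particles have a variable mobility. The Gaussian ensemble is invariant under the Langevin dynamics with \emph{any} deterministic mobility. We therefore give it the mobility of the unfolded DBM. This produces a reference process that is exactly in equilibrium and that solves the same local equation as the DBM, up to a smooth force of size $1/R$ (Section \ref{secloc}).

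As in \cite{BEYY,ES}, we drive both processes by the same noise. We prove that their difference is, in an $L^2$ sense, Lipschitz with constant $O(1/R)$. The absence of any logarithmic loss here is what gives the sharp threshold. The proof combines a Caccioppoli inequality that needs no level repulsion with complex characteristics, used in the spirit of \cite{HL,Bo}.

We then add a feedback drift that makes the difference constant on the window. It has size $1/R$ and acts on $O(n)$ particles for a time $O(n)$, so it costs relative entropy $O(n^2/R^2)$. This is a coupling by change of measure in the sense of \cite{ATW}. Section \ref{secuniv} carries out these steps, and Section \ref{secsharp} derives (b) and (c) from a central limit theorem on scale $R$.

\section{Concepts}\label{secconc}

\subsection{Singular stochastic equations}
For every $\beta>0$ and every ordered initial condition, \eqref{dbm} has a pathwise unique ordered strong solution, and $|\lambda_i-\lambda_j|^{-1}$ is locally integrable in time \cite{CL}. In particular, It\^o's formula applies and the particles are distinct at almost every time.

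We also use the superposition principle \cite[Theorem 2.5]{Tr}. Suppose that a weakly continuous curve of probability measures solves a Fokker--Planck equation, and that the coefficients are integrable in space and time against this curve. Then the associated stochastic equation has a weak solution with these marginals.

For example, consider the Gaussian densities
\begin{equation}\label{gauss}
\pi_{\tau'}(y)\propto\mathbf 1(y_1<\dots<y_M)\prod_{i<j}(y_j-y_i)^\beta\,e^{-\beta|y|^2/(4\tau')},
\end{equation}
which lie in $W^{1,1}(\mathbb R^M)$. As functions of $\tau'$ they solve the Fokker--Planck equation of $\dd y_i=\sigma\dd B_i+\sum_{j\ne i}(y_i-y_j)^{-1}\dd\tau'$. They are therefore the marginals of this process started at zero.

\subsection{Changing the drift}
Let $x$ be a DBM with noise $\sigma\dd B$. Let $\wh x$ solve the same equation, with the same noise and initial condition, and with an additional adapted drift $a$ such that $\int|a|^2\dd s$ is bounded. Here $|\cdot|$ is the Euclidean norm. The logarithmic interaction is convex, so
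\begin{equation}\label{mono}
\frac{\dd}{\dd s}|\wh x-x|^2\le2(\wh x-x)\cdot a .
\end{equation}
Girsanov's theorem gives the existence of $\wh x$. Combined with Pinsker's inequality, it also gives
\begin{equation}\label{girs}
\TV(\operatorname{Law}\wh x,\operatorname{Law}x)\le C\Big(\E\int|a|^2\,\dd s\Big)^{1/2}.
\end{equation}
The drift may depend on $\wh x$ in a bounded Lipschitz way, since Picard iteration then converges by the same convexity.

\subsection{Martingales}
Let $\cM$ be a continuous martingale with $\langle\cM\rangle\le R^C$. Writing it as a time-changed Brownian motion shows that, with high probability,
\begin{equation}\label{mart}
|\cM_{s_2}-\cM_{s_1}|\le\varphi\big(\langle\cM\rangle_{s_2}-\langle\cM\rangle_{s_1}\big)^{1/2}+R^{-10}\qquad\text{for all }s_1<s_2 .
\end{equation}

\section{Localizing the dynamics}\label{secloc}

\subsection{Microscopic coordinates and rigidity}
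Put $\varrho=\varrho_t(E)$, $\tau=Nt\varrho^2$ and $\upsilon=\re m_t(E)/\varrho$. For $t'\in[0,t]$ let $s=N\varrho^2(t'-t)\in[-\tau,0]$ and
\[
x_i(s)=N\varrho\,(\lambda_{L+i}(t')-E)+\upsilon s .
\]
With new standard Brownian motions,
\[
\dd x_i=\sigma\dd B_i+\Big(\sum_{j\ne i}\frac1{x_i-x_j}+\upsilon\Big)\dd s .
\]
Let $\mu_s$ be the image of the measure $N\varrho_{t'}$ in these coordinates, and let $\rho_s$ be its density. From now on we write
\begin{gather*}
m_s(z)=\int\frac{\mu_s(\dd y)}{y-z}-\upsilon,\qquad G_s(z)=\sum_i\frac1{x_i(s)-z}-\upsilon,\\
\Phi_s(x)=\mu_s((-\infty,x])-L,\qquad X_i(s)=\Phi_s(x_i(s)).
\end{gather*}
Thus time $0$ is the final time, $m_0(0)=\ii\pi$ and $|\Phi_0(0)|\le1$. The measure $\sG_n$ is the law of the gaps of $X_0(0),\dots,X_n(0)$. We have $m_s=m_{-\tau}\circ\omega_s$, where $\omega_s(z)=z+(s+\tau)m_s(z)$.

The next two lemmas are proved in the appendices.

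\begin{lemma}\label{flow}
There is a small $c_0>0$ such that $m_s(z)$, $\rho_s(z)$, $\Phi_s(z)$ and $\omega_s(z)$ extend holomorphically to $|s|,|z|<2c_0R$. On this domain $|\omega_s'|\asymp\tau/R$ and
\[
|m_s(z)-\ii\pi|+|\rho_s(z)-1|+|\omega_s(z)/\tau-\ii\pi|\le C(|s|+|z|)/R\le 1/100 .
\]
At real points, $\partial_s\Phi_s=\rho_s\re m_s$.
\end{lemma}

Let $\nu_s=\sum_i\delta_{x_i(s)}-\mu_s$ and $\mathbb D=\{|\re z|\le c_0R,\ 0<\eta\le c_0R\}$. Define
\[
Z_s(z)=\eta\,(G_s(z)-m_s(z)),\qquad h_s(z)=\int\arg(y-z)\,\nu_s(\dd y).
\]

\begin{lemma}\label{law}
There is an event $\Omega$ of high probability on which, for all $s\in[-c_0R,0]$,
\begin{equation}\label{ll}
|Z_s(z)|+|h_s(z)|\le\varphi\qquad\text{for all }z\in\mathbb D\text{ with }\eta\ge\varphi^2 .
\end{equation}
For each such $s$ and $z$, we have $\E\,\mathbf 1_\Omega(|Z_s(z)|+|h_s(z)|)^2\le C\log^2(R/\eta)$.
\end{lemma}

The function $\eta\im G_s$ increases with $\eta$, and $|G_s'|\le\im G_s/\eta$. Hence \eqref{ll} gives $|Z_s|\le C\varphi^2$ for $\eta\le\varphi^2$. With $z_*=\ii c_0R/4$, set
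\[
\Xi_s=1+|h_s(z_*)|+R^{-2}\int_{\mathbb D}|Z_s(z)|\,\dd^2z .
\]
Then $\Xi_s\le C\varphi$ whenever \eqref{ll} holds, and
\begin{equation}\label{Xi}
\E\,\mathbf 1_\Omega\,\Xi_s^2\le C .
\end{equation}
We call $\phi$ \emph{admissible of size $a$} if it is regular of size $a$ and agrees, for $|y|\ge c_0R/2$, with a function that is holomorphic and bounded by $Ca$ on $\{y\in\mathbb C:|y|>c_0R/3\}$.

\begin{corollary}\label{rig}
Suppose that \eqref{ll} holds at time $s$.
\begin{itemize}
\item[(i)] $|X_i-i|\le C\varphi^2$ for $|i|\le c_0R/4$.
\item[(ii)] $|\int\phi\,\dd\nu_s|\le Ca\,\Xi_s$ if $\phi$ is admissible of size $a$.
\item[(iii)] $|\int e(\xi)(X_{\lceil\xi\rceil}-\xi)\,\dd\xi|\le CaR\,\Xi_s$ if $e$ is regular of size $a$ and supported in $|\xi|\le c_0R/5$.
\end{itemize}
\end{corollary}

\begin{proof}
For $z=x+\ii\eta$ we have
\[
\pi\mathbf 1_{y\le x}+\arg(y-z)+\eta\re\frac1{y-z}=O\Big(\frac{\eta^2}{|y-z|^2}\Big).
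\]
Integrating against $\nu_s$ with $\eta=\varphi^2$ gives $|\nu_s((-\infty,x])|\le C\varphi^2$ for $|x|\le c_0R$. This proves (i).

For (ii), glue $\phi(x)+\ii\eta\phi'(x)$ to the holomorphic function by a radial cutoff in $\frac23c_0R\le|z|\le c_0R$. The result $\wt\phi$ satisfies $|\bar\partial\wt\phi|\le Ca|\eta|R^{-2}\mathbf 1_{|z|\le c_0R}$. Since $\nu_s$ has total mass zero, the Cauchy--Pompeiu formula gives $\int\phi\,\dd\nu_s=\pi^{-1}\int\bar\partial\wt\phi\,(G_s-m_s)\,\dd^2z$, and (ii) follows.

For (iii), let $\phi'=e$. By (i) and Taylor's formula, the integral equals $\int\phi\circ\Phi_s\,\dd\nu_s+O(a\varphi^4)$. After subtracting a multiple $O(aR)$ of $\arg(\cdot-z_*)$, the function $\phi\circ\Phi_s$ is admissible of size $aR$.
\end{proof}

\subsection{The unfolded dynamics}
Set $R_1=c_0R/1000$ and $s_0=-R_1/100$. Let $\chi$ be an even cutoff, regular of size $1$, equal to $1$ on $[-R_1,R_1]$ and supported in $[-2R_1,2R_1]$. Put
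\[
k(\xi)=\chi(\xi)/\xi,\qquad A_s(\xi)=\rho_s(\Phi_s^{-1}(\xi))^2 .
\]
For $s\in[s_0,0]$ the mobility $A_s$ is holomorphic on $|\xi|\le100R_1$, where $|A_s-1|\le1/10$. We often omit the subscript $s$.

As long as \eqref{ll} holds, we claim that for $|i|\le10R_1$
\begin{equation}\label{loc}
\dd X_i=\sigma\sqrt{A(X_i)}\,\dd B_i+\Big(A(X_i)\sum_{j\ne i}k(X_i-X_j)+f^X(X_i)\Big)\dd s,
\end{equation}
where $f^X=f_s^X$ is regular of size $\Xi_s/R$ on $|\xi|\le11R_1$. To see this, let
\[
\mathsf K(x,y)=\frac{\rho(x)}{x-y}-\rho(x)^2k(\Phi(x)-\Phi(y)),\qquad |x|\le12R_1 .
\]
The poles cancel, and $\partial_x^l\mathsf K(x,\cdot)$ is admissible of size $R^{-1-l}$. Since $k$ is odd, $\int k(\Phi(x)-\Phi(y))\mu_s(\dd y)=0$. It\^o's formula and $\partial_s\Phi=\rho\re m$ therefore give \eqref{loc} with
\begin{equation}\label{force}
f^X(\Phi(x))=\int\mathsf K(x,y)\,\nu_s(\dd y)-\mathsf K(x,x)+\rho'(x)/\beta .
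\end{equation}
The bound on $f^X$ follows from Corollary \ref{rig}(ii).

\subsection{The reference process}
Let $M\in[5R,50R]$ be even and let $\tau'=M/\pi^2$. Label the points in \eqref{gauss} by $-M/2<i\le M/2$. Their semicircle density $\rho^{\rm G}$, of mass $M$, satisfies $\rho^{\rm G}(0)=1$, and $\int\rho^{\rm G}(y')(y-y')^{-1}\dd y'=y/(2\tau')$ on its support. Put $\Phi^{\rm G}(y)=\int_0^y\rho^{\rm G}$ and $Y_i=\Phi^{\rm G}(y_i)$.

Let $\sG_n^M$ be the law of the gaps of $Y_0,\dots,Y_n$. This is $\sG_n$ for $M$ particles, zero initial data and $E=0$. For these data the parameter \eqref{R} equals $2M/\pi^2\in[R,11R]$.

Choose a deterministic function $d_s:\mathbb R\to[1/2,2]$, regular of size $1$, such that $d_s\,(\rho^{\rm G})^2=A_s\circ\Phi^{\rm G}$ on $[-20R_1,20R_1]$. On $[s_0,0]$ consider
\[
\dd y_i=\sigma\sqrt{d_s(y_i)}\,\dd B_i+\Big[d_s(y_i)\Big(\sum_{j\ne i}\frac1{y_i-y_j}-\frac{y_i}{2\tau'}\Big)+\frac{d_s'(y_i)}\beta\Big]\dd s .
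\]
The generator is $(\beta\pi_{\tau'})^{-1}\sum_i\partial_i\big(\pi_{\tau'}d_s(y_i)\partial_i\,\cdot\,\big)$, and the drift is integrable against $\pi_{\tau'}$. By the superposition principle there is a weak solution that has law $\pi_{\tau'}$ at every time. We take it, together with its Brownian motions, independent of the past of $x$ up to time $s_0$. After time $s_0$ we drive $x_i$ and $y_i$ by the same $B_i$ for all common labels.

Lemma \ref{law} applies to $y(s)$ at each fixed time, with $\varphi$ changed by an immaterial factor $1+o(1)$. For $\eta\ge1$, the statistics $Z$ and $h$ of $y$ have drift and quadratic variation bounded by a power of $R$, as one sees by symmetrizing the pair terms. So \eqref{ll} extends, with high probability, from a fine grid of times to all of $[s_0,0]$. The computation leading to \eqref{force} then shows that \emph{$Y$ solves \eqref{loc} with the same $A$ and $B_i$}, and with a force $f^Y$ obeying the same bounds.

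From now on $\Omega$ is the event that \eqref{ll} holds for both processes, and $\Xi_s$ is the sum of the two corresponding quantities. All stochastic integrals are stopped at the first time $\mathsf T_\Omega\geq s_0$ at which \eqref{ll} fails for one of the processes.

\section{Universal gap statistics in total variation}\label{secuniv}

Let $r_0=R_1/10^4$. Until Subsection \ref{concl} we assume that $(\log R)^p\le n\le r_0/100$. We prove the following in three steps.

\begin{proposition}\label{comp}
$\TV(\sG_n,\sG_n^M)\le Cn/R$.
\end{proposition}

\subsection{Step 1: An energy inequality}
Fix an integer $r\in[n,r_0]$ and a shift $\fc$ with $|\fc|\le\varphi^3$ that is known at time $-2r$. In this subsection $X$ may be any ordered solution of \eqref{loc} with an additional drift $\alpha_i$, provided that $|f^X|\le C\Xi_s/R$ and $|X_i-i|\le r/10$ for $|i|\le10R_1$. Put
\[
\wt Y=Y+\fc,\qquad \wt A=A(\cdot-\fc),\qquad u=X-\wt Y,\qquad T_i=\sum_{|j-i|>r}\big(k(X_i-X_j)-k(Y_i-Y_j)\big).
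\]

For $s\ge-2r$ we use the weight $\theta_s(\xi)=\kappa(s)\zeta(\xi)^2/\psi_s(\xi)$. Here $\kappa(s)=\min\{1,2+s/r\}$, and $\zeta$ is a smooth cutoff on scale $r$, equal to $1$ on $[-4r,4r]$ and supported in $[-5r,5r]$. The function $\psi>0$ is $C^{1,1}$ in $\xi$ and satisfies, for $|\xi|\le8r$,
\begin{equation}\label{psi}
\psi^2\le Cr,\qquad \psi'^2+\psi|\psi''|\le C/r,\qquad|\partial_s\psi^2|\le C .
\end{equation}
Write $\psi_i=\psi(X_i)$ and define
\[
g_i=\int_{\wt Y_i}^{X_i}\theta,\qquad\cH=\sum_ig_i^2,\qquad
\cW=\sum_{|i|\le7r}\Big(\frac{u_i^2}{\psi_i^4}+\frac{\varphi^{12}}{R^2\psi_i^2}+\frac{\Xi_s^2}{R^2}\Big).
\]
Note that $g_i=0$ for $|i|>6r$, and that $\cH=0$ at time $-2r$.

\begin{lemma}\label{energy}
As long as $\psi$ varies by at most a constant factor between $\wt Y_i$ and $X_i$ for each $|i|\le7r$,
\begin{equation}\label{en}
\dd\cH\le\Big(C\cW-\mathcal D+2\sum_ig_i\theta(X_i)\big(\alpha_i+A(X_i)T_i\big)\Big)\dd s+\dd\cM,
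\end{equation}
where $\mathcal D\ge0$ and $\cM$ is a martingale with $\dd\langle\cM\rangle\le C\cH\cW\,\dd s$. If $X$ is the original process, $\psi^2=r$ and $s\ge-r$, one may take
\[
\mathcal D=\frac1{\varphi^7r}\sum_{\substack{|i|,|j|\le3r\\0<|i-j|\le r}}\frac{(u_i-u_j)^2}{(i-j)^2}.
\]
\end{lemma}

\begin{proof}
By \eqref{psi} we have $|\partial_\xi^l\theta|\le Cr^{-l/2}\psi^{-1-l}$ for $l\le2$, and $|\partial_s\theta|\le C\psi^{-3}$. Also $|g_i|\le C|u_i|/\psi_i$, and $A-\wt A$ is regular of size $\varphi^3/R$. The coefficient of $\dd B_i$ in $\dd g_i$ is therefore $O(|u_i|\psi_i^{-2}+\varphi^3(R\psi_i)^{-1})$. This gives the bound on $\langle\cM\rangle$. The same bounds show that $\partial_s\theta$ and the It\^o corrections contribute $O(\cW)$ to the drift of $\cH$.

Let $\ell=\varphi^6$. Write the drifts of $X_i$ and $\wt Y_i$ as
\[
\sum_{0<|j-i|\le r}\frac{A(X_i)}{X_i-X_j}+b_i,\qquad
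\sum_{0<|j-i|\le\ell}\frac{\wt A(\wt Y_i)}{Y_i-Y_j}+\sum_{\ell<|j-i|\le r}\frac{A(\wt Y_i)}{Y_i-Y_j}+\wt b_i .
\]
Since $k$ is odd, rigidity gives $|\sum_{|j-i|>l}k(Y_i-Y_j)|\le C\varphi^2/l$ for $l\ge\ell$. Hence $|\wt b_i|\le1$ and
\[
b_i-\wt b_i=\alpha_i+A(X_i)T_i+O(|u_i|/r+\Xi_s/R).
\]
The contribution $2\sum_ig_i(\theta(X_i)b_i-\theta(\wt Y_i)\wt b_i)$ thus equals the sum in \eqref{en} up to $O(\cW)$.

It remains to bound the contribution of each pair with $0<|i-j|\le r$. We may assume $\theta>0$, by replacing $\zeta$ with $\zeta+\epsilon$ and letting $\epsilon\to0$. For $\gamma\in[0,1]$ define $\xi_i(\gamma)$ by $\int_{\wt Y_i}^{\xi_i}\theta=\gamma g_i$. These points are ordered and move monotonically from $\wt Y_i$ to $X_i$, with velocity $\dot\xi_i=g_i/\theta(\xi_i)$. Put $A_\gamma=\wt A+\gamma(A-\wt A)$ if $|i-j|\le\ell$, and $A_\gamma=A$ otherwise. The pair contributes $2(\Pi(1)-\Pi(0))$, where
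\[
\Pi(\gamma)=\frac{g_i\,(A_\gamma\theta)(\xi_i)-g_j\,(A_\gamma\theta)(\xi_j)}{\xi_i-\xi_j}.
\]
Set
\[
\Gamma_i=\sqrt{A_\gamma(\xi_i)}\,g_i,\qquad\vartheta=\sqrt{A_\gamma}\,\theta,\qquad J=(\log A_\gamma\theta)',\qquad e=\theta\,\partial_\gamma A_\gamma/\sqrt{A_\gamma}.
\]
Subscripts on functions now denote values at $\xi_i$ and $\xi_j$; for $\psi$ this changes only constant factors. Write $[b]=(b_i-b_j)/(\xi_i-\xi_j)$. Differentiating $\Pi$ gives
\begin{equation}\label{pair}
\Pi'=-[\Gamma]^2+[\Gamma](J_i\Gamma_i+J_j\Gamma_j+e_i)+[J]\Gamma_i\Gamma_j+[\vartheta]^2\dot\xi_i\dot\xi_j+[e]\Gamma_j .
\end{equation}
Only $[\Gamma]$ is singular when two particles are close, and its square appears with a good sign.

From \eqref{psi},
\[
|J_i|\le\frac{C}{\sqrt r\,\zeta_i\psi_i},\qquad|[J]|\le\frac C{r\,\zeta_i\zeta_j\psi_i\psi_j},\qquad|[\vartheta]|\le\frac{C\kappa(\zeta_i+\zeta_j)}{\sqrt r\,\psi_i\psi_j}.
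\]
For the middle bound, use $[b'/b]=(b_j[b']-b_j'[b])/(b_ib_j)$ with $b=\zeta,\psi,A_\gamma$. The estimate $\psi_j|[\psi']|\le C/r$ needed here follows from the bound on $\psi''$ if $|\xi_i-\xi_j|\le c\sqrt r\psi_j$, and from the bound on $\psi'$ otherwise. Next, $e=0$ unless $|i-j|\le\ell$, and in that case
\[
|e_i|\le\frac{C\varphi^3}{R\psi_i},\qquad |[e]|\le\frac{C\varphi^3}{R\sqrt r\,\psi_i\psi_j}.
\]
Insert these bounds in \eqref{pair}, and use $|g_i|=\kappa\zeta_i^2|\dot\xi_i|/\psi_i$ and Young's inequality. This gives
\[
\Pi'\le-\frac{[\Gamma]^2}2+\frac Cr\Big(\frac{|g_i|}{\psi_i}+\frac{|g_j|}{\psi_j}\Big)\Big(\frac{|\dot\xi_i|}{\psi_i^2}+\frac{|\dot\xi_j|}{\psi_j^2}\Big)+\frac{C\varphi^6}{R^2\psi_i^2}\mathbf 1_{|i-j|\le\ell}.
\]
Since $\int_0^1|\dot\xi_i|\dd\gamma=|u_i|$, the last two terms give $O(\cW)$ after integration in $\gamma$ and summation over pairs. This proves \eqref{en}.

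In the special case we have $g_i=u_i/\sqrt r$ and $|\xi_i-\xi_j|\le C\varphi^3|i-j|$ for $|i|,|j|\le3r$. Thus
\[
r[\Gamma]^2\ge c\varphi^{-6}\frac{(u_i-u_j)^2}{(i-j)^2}-\frac{Cu_j^2}{R^2},
\]
and the last term again contributes $O(\cW)$.
\end{proof}

\subsection{Step 2: Lipschitz regularity}
We return to the original process $X$. Let $v=X-Y$, and view sequences as step functions, so that $v_s(\xi)=v_{\lceil\xi\rceil}(s)$. From now on $\fc$ is the average of $v$ over $[-3n,-2n]\times[-n,n]$, rounded to $R^{-1}\mathbb Z$. Thus $u=v-\fc$.

\begin{proposition}\label{lip}
Let $T_i$ be defined with $r=n$. There is an event $\Omega'\subset\Omega$ of high probability such that
\[
\E\,\mathbf 1_{\Omega'}\int_{-2n}^0\sum_{|i|\le7n}\Big(\frac{u_i^2}{n^2}+T_i^2\Big)\dd s\le\frac{Cn^2}{R^2}.
\]
\end{proposition}

\begin{proof}
Let $\Omega'$ be the part of $\Omega$ on which \eqref{mart} holds for all the martingales below, for every \emph{deterministic} shift in $R^{-1}\mathbb Z\cap[-\varphi^3,\varphi^3]$. There are polynomially many such martingales. On $\Omega'$ we may therefore use the estimates with the random shift $\fc$.

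Let $\square_r=[-r,0]\times[-r,r]$. For $n\le r\le|s_0|$ put
\[
\cE(r)=r^{-2}\|u\|_{L^2(\square_r)},\qquad\cS(r)=r^{-3/2}\sup_{-r\le s\le0}\|u_s\|_{L^2(-r,r)} .
\]
Let $\cE=R^{-1}+\sup_r\cE(r)$ and $\cS=R^{-1}+\sup_r\cS(r)$, so that $\cE\le\cS$. Since $u\prec1$, scales of order $R$ contribute $O_\prec(1/R)$ to these quantities and to the dyadic sums below. In parts 1 to 3, $r\le r_0$ is a scale of the form $2^jn$ with $j\geq0$, and $\eta_0=r^{9/10}$. Define
\[
U_s(w)=\int\frac{\chi(\xi)v_s(\xi)}{\xi-w}\,\dd\xi,\qquad\bar v_s(\xi)=\frac1\pi\im U_s(\xi+\ii\eta_0).
\]

\smallskip
\emph{Part 1: $v$ is close to its local average $\bar v$.}
Apply Lemma \ref{energy} at scale $r$ with $\psi^2=r$ and $\alpha=0$. We have $\int_{-2r}^0\cW\,\dd s\prec r^2\cE^2$. At this scale,
\[
|T_i|\le \frac{C|u_i|}r+C\sum_{|j|\le3R_1}\frac{|u_j|}{r^2+j^2},\qquad\text{so}\qquad\sum_{|i|\le6r}T_i^2\prec r\cS^2 .
\]
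By \eqref{mart}, the martingale is $O_\prec(r\cE\sup\cH^{1/2}+R^{-10})$. The Cauchy--Schwarz inequality now gives
\[
\sup\cH+\int_{-r}^0\mathcal D\,\dd s\prec r^2\cE\cS .
\]
In particular $\cS(r)^2\prec\cE\cS$. Taking the supremum over $r$, we obtain
\begin{equation}\label{cacc}
\cS\prec\cE,\qquad\int_{-r}^0\mathcal D\,\dd s\prec r^2\cE^2 .
\end{equation}

The function $\bar v$ is the Poisson average of $\chi v$. In $v(\xi)-\bar v(\xi)$, distances larger than $r-1$ and the cutoff $\chi$ contribute $O_\prec(\eta_0|u(\xi)|/r+\eta_0\cS)$. For the smaller distances, use Jensen's inequality and bound the Poisson kernel by $C\eta_0/(i-j)^2$. With \eqref{cacc} this gives $\|v-\bar v\|^2_{L^2(\square_r)}\prec\eta_0r^3\cE^2$, that is,
\begin{equation}\label{poin}
r^{-2}\|v-\bar v\|_{L^2(\square_r)}\prec r^{-1/20}\cE .
\end{equation}

\smallskip
\emph{Part 2: evolution of the averages.}
Let $-r\le s_2\le0$, $|\re w|\le2r$ and $\eta_0\le\im w\le5r$. Solve
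\[
\partial_sw_s=-\ii\pi A_s(w_s),\qquad w_{s_2}=w,
\]
backwards to time $s_0$. The height $\eta_s=\im w_s$ grows at a rate between $0.9\pi$ and $1.1\pi$, and $|w_s|\le R_1/10$. Hence $|w_s|+|s|+n\le Cr^{1/10}\eta_s$. With $\cE'=r^{1/5}\cE$, dyadic summation and \eqref{cacc} give
\begin{equation}\label{sums}
\sum_{|i|\le5R_1}\frac{|u_i|}{|i-w_s|^2}\prec\cE',\qquad\sum_{|i|\le5R_1}\frac{u_i^2}{|i-w_s|^4}\prec\frac{\cE'^2}{\eta_s}.
\end{equation}
For $l\in\{0,1\}$ let
\[
q_s(\xi)=\partial_w^l\frac{\chi(\xi)}{\xi-w_s},\qquad\mathsf e_s=\partial_sq_s-\big(k*(A_sq_s)\big)' .
\]
Write $\langle a,b\rangle=\int ab\,\dd\xi$. We claim that for $s_0\le s_1\le s_2$,
\begin{equation}\label{weak}
\langle v_{s_2},q_{s_2}\rangle-\langle v_{s_1},q_{s_1}\rangle=\int_{s_1}^{s_2}\big(\langle v_s,\mathsf e_s\rangle+\langle f^X_s-f^Y_s,q_s\rangle\big)\dd s+O_\prec(\cE'\eta_0^{-l}).
\end{equation}

Since $\partial_s\langle1,q_s\rangle=\langle1,\mathsf e_s\rangle$, we may replace $v$ by $u$ in \eqref{weak}. We treat $l=0$, using only the bounds $|\partial_\xi^aq|\le C|\xi-w_s|^{-1-a}$ and $|\partial_\xi\partial_sq|\le C|\xi-w_s|^{-3}$. For $l=1$ these bounds, and with them all the errors, carry an extra factor $1/\eta_s$.

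By rigidity and \eqref{sums},
\[
\sum_i\int_{\wt Y_i}^{X_i}q=\langle u,q\rangle+O_\prec(\cE').
\]
We apply It\^o's formula to the left side. The martingale part has quadratic variation $O_\prec(\cE'^2/\eta_s)\dd s$, so its increments are $O_\prec(\cE')$. Here we use \eqref{mart} along a family of curves $w_s$ of mesh $R^{-10}$; then \eqref{weak} extends to all curves by continuity. The time derivative of $q$ gives $\langle u,\partial_sq\rangle+O_\prec(\cE'/\eta_s)$. The forces give $\langle f^X-f^Y,q\rangle+O_\prec(1/(R\eta_s))$.

The remaining drift is $\mathcal B_A(X)-\mathcal B_{\wt A}(\wt Y)$, where
\[
\mathcal B_A(X)=\frac12\sum_{i\ne j}\mathcal K_A(X_i,X_j)+\frac1\beta\sum_i(Aq')(X_i),\qquad
\mathcal K_A(\xi,\xi')=\big((Aq)(\xi)-(Aq)(\xi')\big)k(\xi-\xi').
\]
The kernel is smooth, symmetric and supported in $[-4R_1,4R_1]^2$. It satisfies
\[
|\partial_\xi^a\partial_{\xi'}^b\mathcal K_A|\le C|\xi-w_s|^{-1-a}|\xi'-w_s|^{-1-b}.
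\]
This follows from Taylor's formula if $|\xi-\xi'|\le\frac12\max\{|\xi-w_s|,|\xi'-w_s|\}$, and from the product rule otherwise.

Interpolate linearly between $\wt Y$ and $X$, and use rigidity to replace the sum over $j$ by an integral. For $\xi\in(i-1,i]$, the $i$-th partial derivative of $\mathcal B_A$ along this segment is
\[
\int\partial_\xi\mathcal K_A(\xi,\xi')\,\dd\xi'+O_\prec\Big(\frac1{\eta_s|i-w_s|^2}\Big),
\]
and the integral equals $-(k*(Aq))'(\xi)$. By \eqref{sums},
\[
\mathcal B_A(X)-\mathcal B_A(\wt Y)=-\langle u,(k*(Aq))'\rangle+O_\prec(\cE'/\eta_s).
\]
Finally, $\mathcal K_{A-\wt A}$ obeys the same bounds with a factor $\varphi^3/R$. Its double integral vanishes because $k$ is odd. Replacing the double sum by this integral gives $\mathcal B_{A-\wt A}(\wt Y)\prec1/(R\eta_s)$. Since $\cE\geq 1/R$, integration in time proves \eqref{weak}.

\smallskip
\emph{Part 3: closing the estimate.}
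The Cauchy transform of a regular function supported on scale $R$ is regular of the same size, uniformly up to the real axis. The same holds for $(1-\chi(y))/y$. Up to functions that are regular of size $1/R$ and holomorphic in $w$ for $|w|\le R_1/2$, $\im w>0$, we therefore have
\[
k*\frac{A\chi}{\cdot-w}\ \equiv\ A(w)\;k*\frac1{\cdot-w}\ \equiv\ A(w)\int\frac{\dd y}{y\,(\xi-y-w)}\ =\ \frac{\ii\pi A(w)}{\xi-w}\ \equiv\ \frac{\ii\pi A(w)\chi(\xi)}{\xi-w}.
\]
The $w$-derivatives of the discarded terms are regular of size $R^{-2}$. By the equation for $w_s$, the singular terms in $\mathsf e_s$ cancel. So $\mathsf e_s$ is regular of size $R^{-2-l}$, and it is supported in $[-4R_1,4R_1]$.

By Corollary \ref{rig}(iii) and the regularity of the forces, the integrand in \eqref{weak} is at most $C\Xi_sR^{-1-l}$ in absolute value. Since $\eta_{s_0}\asymp R$, we also have $|\langle v_{s_0},q_{s_0}\rangle|\le C\Xi_{s_0}R^{-l}$. Set
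\[
\Lambda_r=\Xi_{s_0}+\frac1R\int_{s_0}^0\Xi_s\,\dd s+\frac1r\int_{-r}^0\Xi_s\,\dd s .
\]
Then $\Lambda_r\prec1$ on $\Omega$, and $\E\mathbf 1_\Omega\Lambda_r^2\le C$ by \eqref{Xi}. Taking $s_1=s_0$ and then $s_1=-r$ in \eqref{weak} gives
\begin{equation}\label{U}
\begin{aligned}
|\partial_w^lU_{s_2}(w)|&\le C\Lambda_rR^{-l}+O_\prec(\cE'\eta_0^{-l}),\\
|U_{s_2}(w)-U_{-r}(w_{-r})|&\le C\Lambda_r\,r/R+O_\prec(\cE').
\end{aligned}
\end{equation}

To compare two values of $\bar v$ on $\square_r$, follow the two curves back to time $-r$ and join their endpoints by a segment. By \eqref{U}, the values differ by at most $C\Lambda_rr/R+O_\prec(r^{3/10}\cE)$. Together with \eqref{poin}, this gives
\[
\operatorname{osc}(r):=\inf_{a\in\mathbb R}\,r^{-2}\|v-a\|_{L^2(\square_r)}\le C\Lambda_r/R+O_\prec(n^{-1/20}\cE).
\]
Comparing $\fc$ with the average of $v$ on $\square_{4n}$, and then the averages on consecutive dyadic boxes, we get
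\[
\cE(r)\le \frac CR+C\sum_{r'\le4r}\frac{r'}r\operatorname{osc}(r')\qquad\text{for }n\le r\le r_0/4,
\]
where $r'$ runs over the dyadic scales. Hence $\cE\prec R^{-1}+n^{-1/20}\cE$. If $p$ is large, this yields $\cE\prec1/R$. Enlarging $p$ once more, the $O_\prec$ terms in the bound on $\operatorname{osc}(r)$ and in \eqref{U} are smaller than the main terms. We conclude that, for $n\le r\le r_0/4$ and $s\ge-2n$,
\begin{equation}\label{free}
\E\,\mathbf 1_{\Omega'}\cE(r)^2\le C/R^2,\qquad|U_s'(\ii n)|\le C\Lambda_{4n}/R,\qquad|\fc|\le C\Lambda_{4n}.
\end{equation}

\smallskip
\emph{Part 4: the long-range term.}
Estimating $T_i$ by absolute values would lose a logarithm. Instead we compare it with
\[
\int\frac{\chi(\xi)u(\xi)}{(\xi-\ii n)^2}\,\dd\xi=U'(\ii n)+O(|\fc|/R).
\]
Let $|i|\le7n$ and $s\ge-2n$. By rigidity,
\[
T_i=-\int_{|\lceil\xi\rceil-i|>n}k'(i-\xi)u(\xi)\,\dd\xi+O(|u_i|/n)+O_\prec(\cS/n).
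\]
The difference of the two kernels is $O(n(n+|\xi|)^{-3})$ for $|\xi|\le r_0/4$. For $|\xi|\ge r_0/8$ it is regular of size $R^{-2}$. Split it with a regular cutoff, and apply Corollary \ref{rig}(iii) to the outer part. With \eqref{free} this gives
\[
|T_i|\le\frac{C|u_i|}n+C\int_{|\xi|\le r_0/4}\frac{n|u(\xi)|}{(n+|\xi|)^3}\,\dd\xi+\frac{C(\Lambda_{4n}+\Xi_s)}R .
\]
The part of the integral with $n+|\xi|\asymp r$ has norm at most $Cnr^{-1/2}\cE(r)$ in $L^2([-2n,0])$. Summing over dyadic $r$ and using \eqref{free}, we find $\E\mathbf 1_{\Omega'}\int_{-2n}^0\sum_{|i|\le7n}T_i^2\,\dd s\le Cn^2/R^2$. The term $u_i^2/n^2$ is bounded by \eqref{free} with $r=8n$.
\end{proof}

\subsection{Step 3: Merging the gaps}
Let $\delta=R^{-100}$. We use the weight of Step 1 with
\[
r=n,\qquad\psi_s(\xi)^2=|s|+(|\xi|-2n)_+^2/n,\qquad-2n\le s\le-\delta .
\]
It satisfies \eqref{psi}.

Let $\wh x$ agree with $x$ up to time $-2n$ and be driven by the same noise. Put $\wh X_i=\Phi_s(\wh x_i)$, and let $\wh u,\wh T,g,\cH$ be the quantities of Step 1 for $\wh X$. For $|i|\le6n$ we give $\wh x_i$ the additional drift $\alpha_i/\rho_s(\wh x_i)$, where
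\[
\alpha_i=-K\theta(\wh X_i)\,g_i
\]
and $K$ is a large constant. Let $\cC_s=\int_{-2n}^s|\alpha|^2$. The drift is switched off at the time $\mathsf T$, defined as the minimum of $-\delta$, $\mathsf T_\Omega$ and the first time at which $\cH+\cC=1$. If $\mathsf T_\Omega<-2n$, we set $\mathsf T=-2n$.

\begin{lemma}\label{cost}
$\E(\cH_{\mathsf T}+\cC_{\mathsf T})\le Cn^2/R^2$.
\end{lemma}

\begin{proof}
We first check the assumptions of Step 1. By \eqref{mono} and $\cC\le1$, we have $|\wh x-x|\le C\sqrt n$ at all times. Hence $|\wh X_i-i|\le n/10$. In \eqref{force} we have $|\partial_y\mathsf K|\le C(R+|y|)^{-2}$. Also $\sum_j(R+|x_j|)^{-4}\le CR^{-3}$, because $\im G_s(z_*)\le C$. Replacing $x$ by $\wh x$ therefore changes the force by at most $C\sqrt nR^{-3/2}\le C/R$.

Next, for $|i|\le7n$, distinguish two cases. Suppose that $s\ge-n$ and that the segment between $\wt Y_i$ and $\wh X_i$ lies in $[-4n,4n]$. Then $\theta=1/\psi$ on the segment, so $\log\psi$ varies by at most $C|g_i|\le C$. It follows that $\wh u_i^2/\psi_i^4\le C\alpha_i^2/K^2$. In the remaining case $\psi^2\asymp n$ on the whole segment. Thus Lemma \ref{energy} applies.

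The feedback contributes $-2|\alpha|^2/K$ to \eqref{en}. For large $K$ it absorbs the terms $C|\alpha|^2/K^2$, and we get
\begin{equation}\label{fb}
\dd\cH+\frac{\dd\cC}K\le C\sum_{|i|\le7n}\Big(\frac{\wh u_i^2}{n^2}+\wh T_i^2+\frac{\Xi_s^2}{R^2}+\frac{\varphi^{12}}{R^2|s|}\Big)\dd s+\dd\cM .
\end{equation}
The last term in the sum integrates to $O_\prec(n/R^2)$, which is at most $n^2/R^2$.

To handle the other terms, let
\[
\mathcal I=\int_{-2n}^{\mathsf T}\sum_{|i|\le7n}\Big(\frac{u_i^2}{n^2}+T_i^2+\frac{\Xi_s^2}{R^2}\Big)\dd s .
\]
Since $\mathcal I\le R^C$ always, Proposition \ref{lip} and \eqref{Xi} give $\E\mathcal I\le Cn^2/R^2$. We have $\alpha_i\wh u_i\le0$, and $\wh x_i-x_i$ equals $\wh u_i-u_i$ times a factor in $[1/2,2]$. So \eqref{mono} gives
\[
|\wh x-x|^2\le C\int_{-2n}^{\mathsf T}\sum_i|u_i||\alpha_i|\,\dd s\le Cn\,(\mathcal I\cC_{\mathsf T})^{1/2}.
\]
Moreover $|\wh T_i-T_i|\le Cn^{-1}|\wh x_i-x_i|+Cn^{-3/2}|\wh x-x|$. The first three terms in \eqref{fb} therefore integrate to at most $C\mathcal I+C(\mathcal I\cC_{\mathsf T})^{1/2}$. Taking expectations and using Young's inequality completes the proof.
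\end{proof}

\begin{proof}[Proof of Proposition \ref{comp}]
By \eqref{girs} and Lemma \ref{cost}, we may replace $x$ by $\wh x$ at a cost $Cn/R$. The diffusion coefficients of $\wh X_i$ and $\wt Y_i$ differ slightly, so we treat the interval $[-\delta,0]$ by a direct comparison of Gaussian laws.

Integration by parts in \eqref{gauss} gives
\[
\E\sum_{i<j}\frac{j-i}{y_j-y_i}=\frac1{2\tau'}\E\sum_iiy_i\le CR^2 .
\]
Together with Lemma \ref{cost}, this shows that outside an event of probability $O(n/R)$ we have $\mathsf T=-\delta$ and all gaps of $y(-\delta)$ exceed $R^{-3}$. Condition on the past up to time $-\delta$, on this good event. At time $-\delta$ we have $\wh u_i=\sqrt\delta\,g_i$ for $-1\le i\le n+1$. Hence the gaps of both $\wh X$ and $Y$ between these labels exceed $cR^{-3}$.

For either process, take a smooth $b\ge0$ that is supported inside these gaps, equals $1$ on their middle thirds, and satisfies $|b^{(l)}|\le CR^{3l}$. By \eqref{loc}, the linear statistic of $b$ has drift and quadratic variation $O(R^8)\dd s$ up to $\mathsf T_\Omega$. It starts at zero, so with high probability it stays below $1$ until $\min\{0,\mathsf T_\Omega\}$. Then no particle enters a middle third, and the particles $0,\dots,n$ have drifts $O(R^4)$.

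The processes $\Phi_s^{-1}(\wh X_i)$ and $\Phi_s^{-1}(Y_i)$, $0\le i\le n$, have martingale parts $\sigma B_i$. Stop their drifts when this bound fails and remove them by Girsanov's theorem, which costs $O(R^4\sqrt{n\delta})$. Then linearize $\Phi_0$, which costs $O(\sqrt\delta)$ per coordinate. Up to total variation errors of expectation $O(1/R)$, the conditional laws of $(\wh X_i(0))_{i=0}^n$ and $(\wt Y_i(0))_{i=0}^n$ are thus
\[
\bigotimes_{i=0}^n\mathcal N\big(\wh X_i,\sigma^2\delta A(\wh X_i)\big)\qquad\text{and}\qquad\bigotimes_{i=0}^n\mathcal N\big(\wt Y_i,\sigma^2\delta A(Y_i)\big),
\]
with all parameters evaluated at time $-\delta$. The ratios of the variances are $1+O(\varphi^3/R)$. By Pinsker's inequality, the distance between the two laws is at most $C\cH_{\mathsf T}^{1/2}+C\sqrt n\varphi^3/R$, which has expectation $O(n/R)$. Since $\wt Y(0)$ has the same gaps as $Y(0)$, the proposition follows.
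\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}(a)}\label{concl}
Taking marginals extends Proposition \ref{comp} to all $1\le n\le r_0/100$, with the bound $C(n+(\log R)^p)/R$. Apply it with $x$ the Gaussian ensemble of even size $M$. For $n\le cM$ and even $M'\in[2M,10M]$ we obtain
\[
\TV(\sG_n^M,\sG_n^{M'})\le C(n+(\log M)^p)/M .
\]
By dyadic summation, $\sG_n^M$ converges in total variation to a limit $\sS_n$, at the same rate. The triangle inequality gives \eqref{bound} when $R$ is large and $n\le cR$. In the other cases \eqref{bound} holds after enlarging $C$. \qed

\section{Sharpness}\label{secsharp}

\subsection{Fluctuations on scale $R$}
Consider a sequence of data with $R\to\infty$. By Lemma \ref{flow} we may pass to a subsequence along which $\omega_0(R\,\cdot)/\tau$ and $\Phi_0(R\,\cdot)/R$ converge near the origin. Then
\[
\sw(\xi)=\lim\omega_0(\Phi_0^{-1}(R\xi))/\tau
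\]
is holomorphic and injective near $[0,\epsilon]$, with values in $\mathbb C^+$, for a small fixed $\epsilon>0$. For real $\phi\in C_c^\infty(0,\epsilon)$ put
\[
W(\phi)=\frac1R\int\phi'(\xi/R)\,\big(X_{\lceil\xi\rceil}(0)-\xi\big)\,\dd\xi .
\]
Since $\int\phi'=0$, this is a function of the first $\lceil\epsilon R\rceil$ gaps. By Corollary \ref{rig}(iii) and \eqref{Xi}, $\mathbf 1_\Omega W(\phi)$ is bounded in $L^2$. The next lemma is proved by the martingale method of \cite{HL}.

\begin{lemma}\label{clt}
$W(\phi)$ converges in law to a Gaussian variable with mean and variance
\[
\mathsf m(\phi)=-\frac\fb\pi\int\phi'\arg\sw',\qquad
\mathsf v(\phi)=\frac1{\beta\pi^2}\iint\phi'(\xi_1)\phi'(\xi_2)\log\bigg|\frac{\sw(\xi_1)-\overline{\sw(\xi_2)}}{\sw(\xi_1)-\sw(\xi_2)}\bigg|\,\dd\xi_1\dd\xi_2 .
\]
\end{lemma}

\begin{proof}
Let $\wt\phi=\phi(\Phi_0/R)$. On $\Omega$ we have $W(\phi)=\int\wt\phi\,\dd\nu_0+o(1)$. For small $\epsilon'>0$, the difference between $\wt\phi$ and its Poisson average at height $\epsilon'R$ is admissible of size $\epsilon'$. Hence
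\begin{equation}\label{Wh}
W(\phi)=\frac1\pi\int\wt\phi'(x)\,h_0(x+\ii\epsilon'R)\,\dd x+O(\epsilon'\Xi_0)+o(1).
\end{equation}

Take $z,z'$ on this segment, and let $z_s,z_s'$ be the characteristics of Appendix \ref{appB} that end there at time $0$. By \eqref{h}, up to $o(1)$, $h_0(z)$ is the sum of $-\fb\int_{-\tau}^0\im G_s'(z_s)\,\dd s$ and a martingale. The martingales for $z$ and $z'$ have covariation
\[
\frac1\beta\re\int_{-\tau}^0\bigg(\frac{G_s(z_s)-G_s(\bar z_s')}{z_s-\bar z_s'}-\frac{G_s(z_s)-G_s(z_s')}{z_s-z_s'}\bigg)\dd s .
\]

In both integrals we may replace $G_s$ by $m_s$, with an error tending to zero in probability. Indeed, by \eqref{P} the times $s\le-KR$ contribute $O(1/K)$, with $G_s$ or with $m_s$. For $s\ge-KR$ and fixed $K$, the net argument of Appendix \ref{appB} gives $|Z_s|\le\varphi$ on all characteristics ending near $z$. The Schwarz--Pick lemma for $\omega_s$ gives $|\partial z_s/\partial z|\ge\eta_s|\omega_0'(z)|/\im\omega_0(z)\geq c\eta_s/R$. So these characteristics cover a disc around $z_s$ with radius of order $R$. By Cauchy's estimate, the divided differences of $G_s-m_s$ are $O(\varphi/R^2)$, with constants depending on $K$ and $\epsilon'$. Let $R\to\infty$ and then $K\to\infty$.

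Since $\partial_sz_s=-m_s(z_s)$, the resulting integrands are logarithmic derivatives in $s$. The drift becomes $-\fb\arg\omega_0'(z)$, and the covariation becomes
\[
\frac1\beta\log\bigg|\frac{\omega_0(z)-\overline{\omega_0(z')}}{\omega_0(z)-\omega_0(z')}\bigg|-\frac1\beta\log\bigg|\frac{z-\bar z'}{z-z'}\bigg| .
\]
The martingale central limit theorem gives joint Gaussian limits at finitely many points. On the segment we have $|\partial_xh_0|\le C_{\epsilon'}\Xi_0/R$, so the convergence extends to the integral in \eqref{Wh}. Finally let $\epsilon'\to0$. The second logarithm tends to zero in $L^1$, and a change of variables gives the stated formulas.
\end{proof}

\subsection{Proof of Theorem \ref{main}(b)}
One implication follows from (a). For the other, suppose that $\TV(\sG_n,\sS_n)\to0$ and that $n\ge\epsilon R$ along a subsequence. By taking marginals we may assume that $\epsilon$ is small and $n=\lceil\epsilon R\rceil$.

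Let $M=2\lceil KR\rceil$. By (a), $\TV(\sG_n,\sG_n^M)\le C/K+o(1)$. Under $\sG_n^M$, the statistic $W(\phi)$ obeys Lemma \ref{clt} with $\sw(\xi)$ replaced by $\sw^{\rm G}(\xi/K)$, where $\sw^{\rm G}$ is a fixed conformal map. Total variation distance is lower semicontinuous under weak convergence. Letting $R\to\infty$ and then $K\to\infty$, we get
\[
\mathsf v(\phi)=-\frac1{\beta\pi^2}\iint\phi'(\xi_1)\phi'(\xi_2)\log|\xi_1-\xi_2|\,\dd\xi_1\dd\xi_2\qquad\text{for all }\phi .
\]
The difference between this kernel and the one in Lemma \ref{clt} is smooth and symmetric. By polarization, its mixed derivative vanishes. So there is a function $a$ on $(0,\epsilon)$ such that
\[
\frac{4\im\sw(\xi_1)\im\sw(\xi_2)}{|\sw(\xi_1)-\overline{\sw(\xi_2)}|^2}
=1-\bigg|\frac{\sw(\xi_1)-\sw(\xi_2)}{\sw(\xi_1)-\overline{\sw(\xi_2)}}\bigg|^2=1-(\xi_1-\xi_2)^2a(\xi_1)a(\xi_2).
\]
The kernel on the right has rank at most four. On the other hand, for five distinct points $w_i\in\mathbb C^+$ the Cauchy matrix $(\ii/(w_i-\bar w_j))$ is positive definite. By Schur's product theorem, so is $(|w_i-\bar w_j|^{-2})$. The kernel on the left therefore has rank at least five, a contradiction. \qed

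\subsection{Proof of Theorem \ref{main}(c)}
By scaling we may take $t=1$. We use the coordinates centered at $E=0$. At an energy $x\in(-2,2)$ we have $\arg\omega_0'=-\arcsin(x/2)$. This is not an affine function of the unfolded coordinate on any interval. Since $\fb\ne0$, we can choose $\phi$ with $\int\phi=0$ and $\mathsf m(\phi)\ne0$.

Let $\Delta$ be the largest distance between $\sS_n$ and the law of the gaps of $X_i(0),\dots,X_{i+n}(0)$, over $0\le i\le\lceil\epsilon R\rceil$. Each of these laws is $\sG_n$ at an energy where \eqref{R} is of order $N$. Let $D_i$ be the expectation of $X_{i+n}(0)-X_i(0)-n$ truncated at $\pm\varphi^3$. Then $|D_i-D_0|\le4\varphi^3\Delta$. If $n\le R/\varphi^3$, rigidity and summation by parts give
\[
\frac1n\int\phi(\xi/R)\,(D_{\lceil\xi\rceil}-D_0)\,\dd\xi=-\E\,\mathbf 1_\Omega W(\phi)+O(n\varphi^2/R)+o(1)\longrightarrow-\mathsf m(\phi).
\]
Hence $\Delta\ge cn/(R\varphi^3)$. For larger $n$, monotonicity in $n$ gives $\Delta\ge c\varphi^{-6}$. Both bounds imply (c) once $p$ is large. \qed

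\appendix

\section{The semicircular flow}\label{appA}

Let $G$ be, up to a real constant, the Stieltjes transform of a positive measure $\mu$. Put $P=\im G/\eta-G'$. Direct computation gives
\[
\re P=2\eta^2\int\frac{\mu(\dd y)}{|y-z|^4},\qquad P+\ii\eta G''=-4\eta^2\int\frac{\mu(\dd y)}{(y-z)^3(y-\bar z)} .
\]
Consequently,
\begin{equation}\label{herg}
\re P>0,\qquad|P|\le2\im G/\eta,\qquad|P+\ii\eta G''|\le2\re P,\qquad\eta|G''|+\eta^2|G'''|\le6|P| .
\end{equation}

\begin{proof}[Proof of Lemma \ref{flow}]
Take $G=m_{-\tau}$ and $w_0=\omega_0(0)=\ii\pi\tau$, so that $G(w_0)=\ii\pi$. Set $\varkappa=1-\tau G'(w_0)=\tau P(w_0)$. Then $\omega_0'(0)=1/\varkappa$, and $|\omega_0'(0)|$ is the denominator in \eqref{R}. Thus $R=\tau|\varkappa|\in(0,2\tau]$ and $|P(w_0)|=R/\tau^2$.

On the disc $|w-w_0|\le\tau$, the formula for $\re P$ gives $\re P\le CR/\tau^2$ and $|G'''|\le CR/\tau^4$. Integrating from $w_0$ and using \eqref{herg}, we obtain on this disc
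\begin{equation}\label{init}
|G'|\le C/\tau,\qquad|G''|\le CR/\tau^3,\qquad|P|\le CR/\tau^2 .
\end{equation}
Write $w=w_0+\tau\varsigma$. The equation $z=w-(s+\tau)G(w)$ becomes
\[
\frac zR=\frac{\varkappa}{|\varkappa|}\,\varsigma+O(\varsigma^2)-\frac sR\big(\ii\pi+O(\varsigma)\big).
\]
By Rouch\'e's theorem, for complex $|s|,|z|<2c_0R$ it has a unique small solution $\varsigma$. This solution is holomorphic, with $|\varsigma|\le C(|s|+|z|)/R$ and $|\partial_z\varsigma|\asymp1/R$. For real $s\le0$ and $z\in\mathbb C^+$, uniqueness for the self-consistent equation gives $w=\omega_s(z)$ and $G(w)=m_s(z)$.

This extends $\omega$ and $m$. The density extends as $(m_s(z)-\overline{m_{\bar s}(\bar z)})/(2\pi\ii)$. Burgers' equation $\partial_sm=mm'$ gives $\partial_s\int\log(y-z)\mu_s(\dd y)=(\upsilon^2-m_s(z)^2)/2$. Its imaginary part on the real axis is $\partial_s\Phi=\rho\re m$. Together with $\partial_z\Phi=\rho$, this extends $\Phi$.
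\end{proof}

\section{The local law}\label{appB}

We use the method of characteristics, as in \cite{HL}. The ratio $\tau/R$ may be arbitrarily large. To obtain bounds that do not depend on it, we follow $P$ along with $G_s$.

\begin{proof}[Proof of Lemma \ref{law}]
Fix a terminal time in $[-c_0R,0]$ and a terminal point $z$ with $|z|<2c_0R$ and $\eta\ge\varphi^2/2$. Let $z_s=w-(s+\tau)m$, where $m=m_{-\tau}(w)$, be the characteristic that ends there. Then $m_s(z_s)=m$, and $\eta_s=\im z_s$ decreases at the rate $\im m\in[3,4]$. Evaluate $Z_s$, $h_s$ and $P=\im G_s/\eta-G_s'$ at $z_s$, and put $Q=\eta_s^2P$. At time $-\tau$ we have $Z=h=0$, and $|Q|\le C_1R$ by \eqref{init}.

At a fixed point $z$, It\^o's formula gives
\[
\dd G=(GG'+\fb G'')\,\dd s-\sigma\sum_i\frac{\dd B_i}{(x_i-z)^2}.
\]
Along the characteristic, substitute $G'=\im G/\eta_s-P$ and $\im m=\im G-\im Z/\eta_s$. This yields
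\begin{align}
\dd Z&=\big(-PZ+\eta_s^{-2}Z\im Z+\fb\eta_sG''\big)\dd s+\dd\cM^Z,\notag\\
\dd Q&=\big(-PQ+2P\im Z-\im(ZP)-Z\eta_sG''+\fb(\eta_s\im G''-\eta_s^2G''')\big)\dd s+\dd\cM^Q,\notag\\
\dd h&=-\big(\tfrac12\eta_s^{-2}\im (Z^2)+\fb\im G'\big)\dd s+\sigma\sum_i\im\frac1{x_i-z_s}\,\dd B_i .\label{h}
\end{align}
Here $\im G'=-\im P$ and $Q=-2\ii\eta_s^3\sum_i(x_i-z_s)^{-2}(x_i-\bar z_s)^{-1}$. Each of the three martingales therefore has quadratic variation at most $C\eta_s^2\sum_i|x_i-z_s|^{-4}\dd s\le C|P|\,\dd s$.

Stop when $|Z|+|h|$ reaches $\varphi/2$ or $|Q|$ reaches $(C_1+1)R$. Before that time,
\begin{equation}\label{P}
|P|\le C\min\{1/\eta_s,\,R/\eta_s^2\}.
\end{equation}
Hence $\int|P|\,\dd s\le C\log(R/\eta)$ and $\int|Z|^2\eta_s^{-2}\,\dd s\le C$.

Apply It\^o's formula to $(1+|Z|^2)^{1/2}$ and $(1+|Q|^2)^{1/2}$. The terms $-PZ$ and $-PQ$ make nonpositive contributions, since $\re P>0$. By \eqref{herg}, up to the stopping time,
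\[
|Z|+|h|\le C\log(R/\eta)+\cM^*,\qquad|Q|\le C_1R+C\varphi\log R+\cM^* .
\]
Here $\cM^*$ is the sum of the maximal absolute values of three martingales, each with quadratic variation at most $C\log(R/\eta)$. So with high probability the process is never stopped, and \eqref{P} holds along the whole characteristic. The same inequality gives the second moment bound. For the deterministic flow we have $\partial_sQ=-PQ$, so \eqref{P} also holds with $m_s$ in place of $G_s$.

Finally, take a union bound over terminal times and points in a net of mesh $R^{-10}$. At times $|s|=O(R)$, neighboring characteristics are $O(R^{-10})$ apart. The bound $|G'|\le\im G/\eta$ then extends the estimate from the net to all points.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{ATW} M. Arnaudon, A. Thalmaier, F.-Y. Wang, Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below, Bull. Sci. Math. 130 (2006).
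\bibitem{AL} T. Assiotis, F. Li, Infinite-dimensional Dyson Brownian motion(s), arXiv:2609.26386.
\bibitem{Bi} P. Biane, On the free convolution with a semi-circular distribution, Indiana Univ. Math. J. 46 (1997).
\bibitem{Bo} P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, J. Eur. Math. Soc. 24 (2022).
\bibitem{BEYY} P. Bourgade, L. Erd\H os, H.-T. Yau, J. Yin, Fixed energy universality for generalized Wigner matrices, Comm. Pure Appl. Math. 69 (2016).
\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.
\bibitem{CL} E. C\'epa, D. L\'epingle, Diffusing particles with electrostatic repulsion, Probab. Theory Related Fields 107 (1997).
\bibitem{CNV} T. Claeys, T. Neuschel, M. Venker, Boundaries of sine kernel universality for Gaussian perturbations of Hermitian matrices, Random Matrices Theory Appl. 8 (2019).
\bibitem{DJ} M. Duits, K. Johansson, On mesoscopic equilibrium for linear statistics in Dyson's Brownian motion, Mem. Amer. Math. Soc. 255 (2018).
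\bibitem{Dy} F. J. Dyson, A Brownian-motion model for the eigenvalues of a random matrix, J. Math. Phys. 3 (1962).
\bibitem{ERSY} L. Erd\H os, J. A. Ram\'irez, B. Schlein, H.-T. Yau, Universality of sine-kernel for Wigner matrices with a small Gaussian perturbation, arXiv:0905.2089.
\bibitem{ES} L. Erd\H os, K. Schnelli, Universality for random matrix flows with time-dependent density, arXiv:1504.00650.
\bibitem{HL} J. Huang, B. Landon, Local law and mesoscopic fluctuations of Dyson Brownian motion for general $\beta$ and potential, arXiv:1612.06306.
\bibitem{LSY} B. Landon, P. Sosoe, H.-T. Yau, Fixed energy universality of Dyson Brownian motion, Adv. Math. 346 (2019).
\bibitem{LY} B. Landon, H.-T. Yau, Convergence of local statistics of Dyson Brownian motion, Comm. Math. Phys. 355 (2017).
\bibitem{Tr} D. Trevisan, Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients, Electron. J. Probab. 21 (2016).
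\bibitem{VV} B. Valk\'o, B. Vir\'ag, Continuum limits of random matrices and the Brownian carousel, Invent. Math. 177 (2009).
\bibitem{Zh} A. Zhang, Quantitative gap universality for Wigner matrices, arXiv:2507.20442.
\end{thebibliography}
}

\end{document}
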